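\documentclass[10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\lp}{\mathsf{lp}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\WVD}{\textsc{Weighted} $\F$-\textsc{Vertex Deletion}}
\newcommand{\WED}{\textsc{Weighted} $\F$-\textsc{Edge Deletion}}
\newcommand{\WLC}{\textsc{Weighted} $k$-\textsc{Linkage Cover}}

\title{A Polylogarithmic Approximation for\\ Weighted Deletion to Every Minor-closed Class}
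\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In \WVD\ one has to remove a cheapest set of vertices from a graph so that the rest belongs to the class $\F$. For minor-closed classes of bounded treewidth a constant-factor approximation is known. Once $\F$ contains all planar graphs, the published results leave open even a ratio of $n^{o(1)}$ in polynomial time. We give a deterministic polynomial-time $\Oh(\log^2 n)$-approximation for \emph{every} minor-closed class and arbitrary weights. The same holds for edge deletion and for classes defined by finitely many excluded topological minors. The guarantee is relative to the natural linear program, whose integrality gap is $\Omega(\log n)$ for every proper minor-closed class that contains all forests. The main ingredient is a structural theorem on graphs with vertex lengths: if any two small vertex sets that can be joined by disjoint paths can be joined by short disjoint paths, in \emph{some} order, then every solvable instance of the $k$-disjoint paths problem has a short solution.
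\end{abstract}

\noindent{\bf keywords}: Approximation algorithms, Graph minors, Linkages, Integrality gap, Graph modification problems.

\section{Introduction}

Let $\F$ be a class of graphs. An instance of \WVD\ is a graph $G$ with non-negative vertex weights, and a solution is a vertex set $S$ with $G-S\in\F$, whose weight is to be minimized. In \WED\ the edges carry the weights and are the objects removed. Taking for $\F$ the edgeless graphs, the forests, or the planar graphs, we obtain \textsc{Vertex Cover}, \textsc{Feedback Vertex Set}, and \textsc{Vertex Planarization}. The vertex problem is {\sf APX}-hard for every non-trivial hereditary class~\cite{LY}. Kim, Lee, and Thilikos~\cite{KLT} found a constant-factor approximation for the class of $\theta_c$-minor-free graphs, and raised the question of how well the weighted problem can be approximated for minor-closed classes in general.

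\medskip
\noindent{\bf Known results.}
A minor-closed class has bounded treewidth exactly when it excludes a planar graph, and this case is by now well understood. Without weights, constant ratios were obtained by Fomin, Lokshtanov, Misra, and Saurabh~\cite{FLMS} and by Gupta, Lee, Li, Manurangsi, and W\l{}odarczyk~\cite{GLLMW}. With weights, Agrawal, Lokshtanov, Misra, Saurabh, and Zehavi~\cite{ALMSZ} achieved polylogarithmic ratios (see also~\cite{BRU}), and W\l{}odarczyk~\cite{Wlo} later gave a randomized constant-factor approximation. All these algorithms use the fact that $G-S$ has balanced separators of constant size.

Much less is known when the treewidth of $\F$ is unbounded. For unweighted \textsc{Vertex Planarization}, the work of Kawarabayashi and Sidiropoulos~\cite{KS} and of Jansen and W\l{}odarczyk~\cite{JW} gives the ratio $\Oh_\varepsilon(\opt^\varepsilon)$ in polynomial time and a polylogarithmic ratio in quasi-polynomial time. These results rely on planar embeddings. We know of no published polynomial-time algorithm with ratio $n^{o(1)}$ on general inputs for any proper minor-closed class of unbounded treewidth. See Table~\ref{tab}.

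\begin{table}[h]
\centering
\begin{tabular}{|l|l|}
\hline
Class $\F$ & Ratio with vertex weights \\ \hline
Forests & $2$~\cite{BBF,BG} \\
$\theta_c$-minor-free & $\Oh_c(1)$~\cite{KLT} \\
Minor-closed, bounded treewidth & $\Oh_\F(1)$, randomized~\cite{Wlo} \\
Minor-closed, arbitrary & $\Oh_\F(\log^2 n)$ (Theorem~\ref{thm:main}) \\
Finitely many excluded topological minors & $\Oh_\F(\log^2 n)$ (Theorem~\ref{thm:main}) \\ \hline
\end{tabular}
\caption{Polynomial-time approximations for \WVD.}\label{tab}
\end{table}

\noindent{\bf Our result and the key ideas.}
We remove the restriction on the treewidth.

\begin{theorem}\label{thm:main}
Let $\F$ be a minor-closed class or, more generally, a class defined by finitely many excluded topological minors. Then \WVD\ and \WED\ admit deterministic polynomial-time approximation algorithms with ratio $\Oh_\F(\log^2 n)$. For integer weights the ratio is also $\Oh_\F(\log^2(\opt+1))$.
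\end{theorem}

The theorem applies, for example, to graphs of bounded genus, to linklessly embeddable graphs, and to $K_h$-minor-free graphs. The degree of the polynomial depends on $\F$. We do not obtain a constant ratio, and Appendix~\ref{app} shows that no rounding of the relaxation used here can.

Theorem~\ref{thm:main} is a special case of a result on disjoint paths. A \emph{$k$-linkage} is a union of at most $k$ vertex-disjoint paths, and its \emph{pattern} is the set of the pairs of ends of these paths. In \WLC\ we are given a graph $G$, vertex weights $w$, and a list $\D$ of patterns with at most $k$ pairs each. A \emph{cover} is a vertex set that meets every linkage whose pattern is in $\D$, and we want a cover of minimum weight. The natural relaxation is
\begin{equation}\label{eq:lp}
\lp:=\min\Big\{\sum_{v}w(v)x(v)\ :\ x\ge 0,\ \ x(L)\ge 1\text{ for every linkage $L$ with pattern in }\D\Big\},
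\end{equation}
where $x(L)$, the \emph{length} of $L$, is the sum of $x$ over the vertices of $L$.

\begin{theorem}\label{thm:cover}
For every $k$, a deterministic polynomial-time algorithm finds, for every instance of \WLC, a cover of weight $\Oh_k(\log^2 n)\cdot\lp$. For integer weights the cover also has weight $\Oh_k(\log^2(\lp+1))\cdot\lp$.
\end{theorem}

For $k=1$ this is the multicut problem, which is solved by cutting the graph into pieces of small diameter~\cite{LR,GVY}. For larger $k$, a small diameter says little about the length of a linkage, and there is no min--max theorem for linkages from which cuts could be extracted. Such a theorem does exist when the pairing of the ends is not prescribed, and our main point is that this easier situation is the only one that matters.

Let $A$ and $B$ be vertex sets of the same size $j$, not necessarily disjoint. An \emph{$(A,B)$-connector} is a union of $j$ disjoint paths, each from $A$ to $B$. If one exists, $A$ and $B$ are \emph{linked}. A graph with vertex lengths $x$ is \emph{$q$-tame} if, for every $j\le q$, any two linked sets of size $j$ have a connector of length at most $j$.

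\begin{theorem}\label{thm:short}
For every $k$ there are integers $q$ and $\lambda$ and a polynomial-time algorithm that, given a $q$-tame graph and a $k$-linkage in it, finds a linkage with the same pattern and length at most $\lambda$.
\end{theorem}

\begin{theorem}\label{thm:tame}
For every $q$ there is a polynomial-time algorithm that, given a graph $G$ with weights $w$ and lengths $x$, finds a vertex set $Y$ such that $G-Y$ is $q$-tame and $w(Y)=\Oh_q(\log^2 n)\cdot\nu$, where $\nu=\sum_v w(v)x(v)$. For integer weights also $w(Y)=\Oh_q(\log^2(\nu+2))\cdot\nu$.
\end{theorem}

Together these two statements round~\eqref{eq:lp}: if $x$ is feasible and $G-Y$ is tame for the lengths $2\lambda x$, then no pattern of $\D$ survives in $G-Y$.

Theorem~\ref{thm:short} is proved in Section~\ref{sec:struct}. A long linkage either crosses a long sequence of small separators, or visits a highly connected part of the graph at many distant places. In the first case we shortcut it by a pumping argument of the kind used to bound the size of obstructions~\cite{Lag}. The second case is the harder one. Irrelevant vertex theorems free some part of the graph from the linkage, but that part may have length zero. We use a confluent flow~\cite{CKLRSV} to distribute the length of the linkage over many disjoint trees attached to a grid, and then show that one of these trees can be avoided entirely.

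Theorem~\ref{thm:tame} belongs to the area of multi-route cuts~\cite{CK,BC,KoS,CMVZ}. As in region growing for such cuts, a pair that violates tameness yields a nested family of separations, in each of which all but a few separator vertices can be deleted (Section~\ref{sec:moat}). The vertices that are not deleted keep the two sides connected, so later cuts may cross earlier ones and the usual charging argument fails. In Section~\ref{sec:tame} we count the cuts instead, separately for each scale of weight. Section~\ref{sec:round} assembles the algorithm.

\section{Basic definitions and preliminary results}\label{sec:prelim}

Graphs are finite, simple, and undirected, and $n$ is the number of vertices of the input graph. Weights $w$ and lengths $x$ are non-negative rational functions on the vertices, extended to vertex sets and subgraphs by summation. A path may consist of a single vertex. The ends of the paths of a linkage are its \emph{terminals}, and two linkages are \emph{equivalent} if they have the same pattern.

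A \emph{separation} of $G$ is a pair $(A,B)$ of vertex sets with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. The orders of $(A\cup A',B\cap B')$ and $(A\cap A',B\cup B')$ add up to the sum of the orders of $(A,B)$ and $(A',B')$. A set $Z$ is \emph{well-linked} if any two of its subsets of equal size are linked. In that case every separation $(A,B)$ satisfies $\min\{|A\cap Z|,|B\cap Z|\}\le|A\cap B|$.

\paragraph{Minors and rerouting.}
A \emph{model} of a graph $J$ in $G$ consists of disjoint trees of $G$, one \emph{branch set} for each vertex of $J$, and of one edge between the two corresponding trees for each edge of $J$. We identify a model with the subgraph it forms. A \emph{$g$-grid} in $G$ is a model of the $(g\times g)$-grid. Its \emph{rows} and \emph{columns} are the connected subgraphs that correspond to those of the grid.

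\begin{proposition}[\cite{RS13}]\label{prop:alg}
For a fixed graph $J$, one can find in polynomial time a model of $J$ in $G$ in which a bounded number of given vertices lie in prescribed branch sets, if there is one. In particular, for fixed $k$ one can find a $k$-linkage with a given pattern, if there is one.
\end{proposition}

\begin{proposition}[{\cite[(6.1)]{RS13}}]\label{prop:clique}
Let $G$ contain a $k$-linkage $L$ and a model of $K_p$ with $p>8k$. Then $G$ has a separation $(A,B)$ of order at most $2k$ such that some branch set lies in $B\setminus A$ and, for every $v\in B\setminus A$, the graph $G-v$ contains a linkage equivalent to $L$.
\end{proposition}

\begin{proposition}[\cite{RS13,FLPSZ}]\label{prop:wall}
For all $k,p,g$ there is an integer $t$ with the following property. If $G$ has no $K_p$-minor, $\tw(G)\ge t$, and $L$ is a $k$-linkage in $G$, then $G$ contains a linkage equivalent to $L$ and a $g$-grid that are disjoint from each other.
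\end{proposition}

Proposition~\ref{prop:wall} is the Flat Wall Theorem~\cite{RS13} followed by the irrelevant wall lemma of Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi~\cite{FLPSZ}, with the terminals as roots. That lemma, which rests on~\cite[(3.1)]{RS22}, finds in a large flat wall a large subwall whose deletion preserves all small rooted topological minors. A similar statement is proved in~\cite{BST}.

\begin{proposition}[\cite{MSW}]\label{prop:grid}
\emph{(i)} For every $g$ there is an integer $\kappa(g)$ such that, if $Z$ is a well-linked set of size at least $\kappa(g)$ in $G$, then $G$ has a $g$-grid each row of which contains a vertex of $Z$.

\emph{(ii)} Let $X$ be a set of $N$ vertices and let $\Gamma$ be a $g$-grid in $G$ with $g>N(3N+1)$. Suppose that no separation $(A,B)$ of order less than $N$ has $X$ inside $A$ and a row of $\Gamma$ inside $B$. Then $G$ has an $(N+1)$-grid in which each of the first $N$ branch sets of the first column contains a vertex of $X$, and all branch sets of the other columns are branch sets of $\Gamma$.
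\end{proposition}

Part (ii) is a case of~\cite[(2.1)]{MSW}. Part (i) is~\cite[(1.2)]{MSW}, applied to any $g$ vertices of $Z$ and to the tangle of order $\lfloor|Z|/3\rfloor$ that points towards the majority of $Z$.

\paragraph{Tree decompositions.}
We write $(T,\chi)$ for a tree decomposition with bags $\chi(t)$. The \emph{adhesion} of an edge $tt'$ of $T$ is $|\chi(t)\cap\chi(t')|$. Suppose that a graph has two families of $t$ disjoint connected subgraphs, and that every member of the first meets every member of the second. The unions of one member from each family then form a bramble of order at least $t$, so the treewidth is at least $t-1$~\cite{ST}.

\begin{proposition}[\cite{CDHH}]\label{prop:lean}
For every $q$, every graph has a tree decomposition $(T,\chi)$ with all adhesions less than $q$ and with the following property. For all nodes $s,t$, possibly equal, and all $j\le q$, any $j$ vertices of $\chi(s)$ and any $j$ vertices of $\chi(t)$ are linked, unless some edge on the path of $T$ from $s$ to $t$ has adhesion less than $j$.
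\end{proposition}

\paragraph{Confluent flows.}
The next result is due to Chen, Kleinberg, Lov\'asz, Rajaraman, Sundaram, and Vetta.

\begin{proposition}[\cite{CKLRSV}]\label{prop:flow}
Let $r_1,\dots,r_N$ be distinct vertices of a graph with non-negative vertex demands $d$. Suppose that all demands can be routed simultaneously to $\{r_1,\dots,r_N\}$ so that the flow through every vertex, its own demand included, is at most $\Delta$. Then one can find in polynomial time disjoint trees $K_1,\dots,K_N$ that cover all vertices of positive demand and satisfy $r_i\in V(K_i)$ and $d(K_i)\le(1+\ln N)\Delta$ for every $i$.
\end{proposition}

\section{A structural theorem}\label{sec:struct}

This section contains the proof of Theorem~\ref{thm:short}. The first three lemmas deal with highly connected parts of a graph and do not use tameness. Throughout, $k\ge1$.

Let $F$ be a subgraph of $G$. A linkage $L$ is \emph{$F$-minimal} if every equivalent linkage in $L\cup F$ uses all edges of $E(L)\setminus E(F)$. For any linkage $L$, the graph $L\cup F$ contains an equivalent $F$-minimal linkage. We can find one by deleting edges outside $F$ for as long as Proposition~\ref{prop:alg} confirms that the pattern survives. This extremal choice is a standard tool when $F$ is a union of disjoint paths or cycles (see~\cite{GST}). We need it for walls and for forests.

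\begin{lemma}\label{lem:free}
For all $k$ and $g\ge2$ there is an integer $f(k,g)$ with the following property. If $F$ is planar, $L$ is an $F$-minimal $k$-linkage, and $\tw(L\cup F)\ge f(k,g)$, then $L\cup F$ contains a linkage $L'$ equivalent to $L$ and a $g$-grid disjoint from $L'$. Every such grid lies in $F$.
\end{lemma}

\begin{proof}
Obtain $H$ from $L\cup F$ by subdividing each edge outside $F$ once. Every linkage of $H$ with the pattern of $L$ contains all the new vertices. Let $p=8k+1$ and suppose that $H$ has a model of $K_p$. Take the separation $(A,B)$ of Proposition~\ref{prop:clique}. No new vertex lies in $B\setminus A$, so all edges of $H[B\setminus A]$ belong to $F$, and this graph is planar. On the other hand, at least $p-2k\ge5$ branch sets avoid $A\cap B$. They all lie in $B\setminus A$, because one of them does and they are pairwise adjacent. This is a contradiction.

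Thus $H$ has no $K_p$-minor, and Proposition~\ref{prop:wall} gives $L'$ and the grid when $f(k,g)$ is large enough. As $L'$ uses all edges outside $F$, a grid disjoint from $L'$ lies in $F$.
\end{proof}

In particular, if $F$ is a forest and $L$ is $F$-minimal, then $\tw(L\cup F)<f(k,2)$.

\begin{lemma}\label{lem:peel}
For every $k$ there is an integer $N_1(k)$ with the following property. Let $L$ be a $k$-linkage in a graph $H$, let $\Gamma$ be an $N$-grid disjoint from $L$, and let $I\subseteq\{1,\dots,N\}$ have at least $N_1(k)$ elements. Let $K_i$, $i\in I$, be disjoint trees in $H-V(\Gamma)$, where $K_i$ has a root $r_i$ adjacent to the first branch set of the $i$-th row of $\Gamma$. Then some linkage of $H$ equivalent to $L$ is disjoint from one of these trees.
\end{lemma}

\begin{proof}
Set $t=f(k,2)+1$, $n_t=t$, and $n_{j-1}=(k+j)(n_j+2)^2$ for $j=t,\dots,1$, and let $N_1(k)=n_0$. Let $F$ be the union of the trees. We replace $L$ by an equivalent $F$-minimal linkage in $L\cup F$. It is still disjoint from $\Gamma$, and now $\tw(L\cup F)<t-1$.

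Suppose that every linkage equivalent to $L$ meets every tree. For $j=0,\dots,t$ we construct a linkage $L_j$ equivalent to $L$ and a set $I_j\subseteq I$ with $|I_j|\ge n_j$, and for $j\ge1$ also a subpath $Q_j$ of $L$ and indices $a_j,b_j\in I$, such that:
\begin{enumerate}
\item[(a)] $Q_1,\dots,Q_j$ are disjoint, and each of them meets $K_i$ for every $i\in I_j$;
\item[(b)] $a_1<\dots<a_j<i<b_j<\dots<b_1$ for every $i\in I_j$;
\item[(c)] $L_j$ is the union of $L-V(Q_1\cup\dots\cup Q_j)$ and $j$ detours, the $h$-th of which has its vertices in $K_{a_h}\cup\Gamma_h\cup K_{b_h}$.
\end{enumerate}
Here $\Gamma_h$ is the part of $\Gamma$ that runs along row $a_h$ from column $1$ to column $t-h+1$, along this column to row $b_h$, and along row $b_h$ back to column $1$. By (b), the graphs $\Gamma_h$ are pairwise disjoint.

Start with $L_0=L$ and $I_0=I$, and let $j\ge1$. For $i\in I_{j-1}$, let $u_i$ be a vertex of $L_{j-1}\cap K_i$ that is closest to $r_i$ in $K_i$. By (b) and (c), it lies on one of the fewer than $k+j$ paths that form $L-V(Q_1\cup\dots\cup Q_{j-1})$. One of these paths therefore contains $(n_j+2)^2$ of the vertices $u_i$. By the Erd\H{o}s--Szekeres theorem, $n_j+2$ of them occur along it in the order of their indices. Let $a_j$ and $b_j$ be the smallest and the largest of these indices, and let $I_j$ consist of the others. Let $Q_j$ be the subpath strictly between $u_{a_j}$ and $u_{b_j}$.

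To obtain $L_j$, replace $Q_j$ by a detour that goes from $u_{a_j}$ to $r_{a_j}$ in $K_{a_j}$, then through $\Gamma_j$, and then from $r_{b_j}$ to $u_{b_j}$ in $K_{b_j}$. By the choice of the vertices $u_i$, this detour meets $L_{j-1}$ only in its ends. Hence $L_j$ is a linkage equivalent to $L$, and (a)--(c) hold.

In the end, $L\cup F$ contains $t$ disjoint paths each of which meets the same $t$ disjoint trees. So $\tw(L\cup F)\ge t-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:thick}
For every $k$ there are an integer $q$ and a polynomial-time algorithm for the following task. The input consists of a graph $H$ with lengths $x\le1$, a $k$-linkage $L$, a number $M\ge1$, disjoint paths $S_1,\dots,S_q$ of length at least $M$ each, and a well-linked set $Z=\{z_1,\dots,z_q\}$ with $z_i\in V(S_i)$. The output is a linkage $L'$ equivalent to $L$ with $x(L')\le x(H)-M$.
\end{lemma}

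\begin{proof}
Choose $N$ with $N/(6(1+\ln N))\ge N_1(k)$, and let $g_1=10N^2$. Choose $g_0\ge2N$ so large that every $g_0$-grid contains a planar subgraph, namely a subdivided wall, of treewidth at least $f(k,g_1)$. Let $q=\max\{\kappa(g_0),\,5N+2k+1\}$.

By Proposition~\ref{prop:grid}(i), $H$ has a $g_0$-grid $\Gamma_0$ with a vertex of $Z$ in every row. Let $F$ be a planar subgraph of $\Gamma_0$ of treewidth at least $f(k,g_1)$. Applying Lemma~\ref{lem:free} to an $F$-minimal linkage equivalent to $L$, we obtain an equivalent linkage $L_1$ and a $g_1$-grid $\Gamma_1\subseteq\Gamma_0$ disjoint from it. We may assume that $x(L_1)>x(H)-M$, as otherwise we return $L_1$. Cut each path of $L_1$ into disjoint subpaths with lengths in $[2M,3M]$, called \emph{pieces}, and a remainder of length less than $2M$.

Call a separation $(A,B)$ of $H$ \emph{small} if its order is less than $N$ and $|A\cap Z|<N$. Since $Z$ is well-linked, for every separation $(A,B)$ of order less than $N$ one of $(A,B)$ and $(B,A)$ is small. Call a set $X$ of at most $N$ vertices \emph{free} if no small separation $(A,B)$ of order less than $|X|$ has $X\subseteq A$.

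\begin{claim}\label{cl:free}
There is a free set of $N$ vertices that lie on $N$ different pieces.
\end{claim}

\begin{claimproof}
Let $X$ be a maximal free set whose vertices lie on different pieces, and suppose that $|X|<N$. Consider the small separations $(A,B)$ of order $|X|$ with $X\subseteq A$; one of them is $(X,V(H))$. Let $(A,B)$ and $(A',B')$ be two of them. As $X$ is free, $(A\cap A',B\cup B')$ has order at least $|X|$. Hence $(A\cup A',B\cap B')$ has order at most $|X|$. It is small, because $B\cap B'$ contains more than $q-2N\ge N$ vertices of $Z$, and so its order is exactly $|X|$. Consequently there is such a separation $(A,B)$ whose first side contains the first sides of all the others.

If $v$ lies on a piece disjoint from $X$, then $X\cup\{v\}$ is not free, and so $v\in A$. The vertices outside $A$ thus lie outside $L_1$, on a remainder, or on one of fewer than $N$ pieces. Their total length is less than $(1+2k+3N)M$. But a path $S_i$ that meets $A$ either has $z_i\in A$ or meets $A\cap B$, so fewer than $2N$ of these paths meet $A$. The length outside $A$ is therefore more than $(q-2N)M\ge(1+2k+3N)M$, a contradiction.
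\end{claimproof}

Let $X$ be as in Claim~\ref{cl:free}.

\begin{claim}\label{cl:link}
No separation $(A,B)$ of order less than $N$ has $X$ inside $A$ and a row of $\Gamma_1$ inside $B$.
\end{claim}

\begin{claimproof}
Suppose that $(A,B)$ does. Since $X$ is free, $(B,A)$ is small. A row of $\Gamma_0$ that meets $B$ contains a vertex of $B\cap Z$ or of $A\cap B$. Hence fewer than $2N$ rows meet $B$, and in particular some row does not. It follows that every column of $\Gamma_0$ that meets $B$ also meets $A\cap B$, so there are fewer than $N$ such columns. Thus fewer than $2N^2$ branch sets of $\Gamma_0$ meet $B$, and $\Gamma_0$ has fewer than $4N^2$ edges between them. Branch sets are trees, so every cycle of $\Gamma_0$ inside $B$ uses one of these edges.

Every column of $\Gamma_1$ meets $B$. Grouping these columns in consecutive pairs gives $5N^2$ disjoint connected subgraphs of $\Gamma_0$, each with a cycle. More than $5N^2-N\ge4N^2$ of them avoid $A\cap B$ and therefore lie inside $B$. This is a contradiction.
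\end{claimproof}

By Claim~\ref{cl:link}, Proposition~\ref{prop:grid}(ii) applies to $X$ and $\Gamma_1$. In the resulting $(N+1)$-grid, let $R_1,\dots,R_N$ be the first $N$ branch sets of the first column, and let $\Gamma$ be the $N$-grid that remains when the first column and the last row are removed. Then $\Gamma$ is disjoint from $L_1$. Let $r_i\in V(R_i)$ be adjacent to the first branch set of the $i$-th row of $\Gamma$, and let $P_i$ be the piece that contains the vertex of $X$ in $R_i$.

Give every vertex $v$ of $P_1\cup\dots\cup P_N$ the demand $x(v)$, and every other vertex the demand $0$. Route the demands of $P_i$ to $r_i$ inside the connected graph $P_i\cup R_i$. This is a flow in $H-V(\Gamma)$. Every vertex belongs to at most two of the graphs $P_i\cup R_i$, so at most $6M$ units pass through it. Proposition~\ref{prop:flow} gives disjoint trees $K_i\ni r_i$ in $H-V(\Gamma)$, each with demand at most $6M(1+\ln N)$. The total demand is at least $2MN$, and the trees with demand less than $M$ account for at most $MN$ of it. Hence at least $N/(6(1+\ln N))\ge N_1(k)$ trees have length at least $M$. By Lemma~\ref{lem:peel}, some linkage $L'$ equivalent to $L_1$ avoids one of them, and then $x(L')\le x(H)-M$.

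All steps take polynomial time. We find $\Gamma_0$ and the pair $(L_1,\Gamma_1)$ by Proposition~\ref{prop:alg}. For the $(N+1)$-grid we try all sets $X$ of $N$ vertices on different pieces and all of the boundedly many ways to choose $\Gamma$ from the branch sets of $\Gamma_1$; finding $R_1,\dots,R_N$ is then a disjoint paths problem. Finally, we search for $L'$ in $H-V(K_i)$ for every tree $K_i$ of length at least $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $q$ be as in Lemma~\ref{lem:thick} and let $M=q4^q+1$. Let $r$ be larger than the number of types defined in Case~2 below, which depends only on $k$ and $q$. Set
\[
d=2q\big((2r)^q+1\big),\qquad m=2^d,\qquad \lambda=km(M+1).
\]
Let $G$ be $q$-tame. Applying the definition to $A=B=\{v\}$ shows that $x\le1$. Let $L$ be a $k$-linkage with $x(L)>\lambda$. We find in polynomial time an equivalent linkage of length at most $x(L)-1$. As $x(L)\le n$, repeating this step proves the theorem.

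Some path of $L$ has length more than $m(M+1)$. It therefore begins with $m$ consecutive disjoint subpaths with lengths in $[M,M+1]$, which we call \emph{segments}. Let $(T,\chi)$ be a tree decomposition of $G$ as in Proposition~\ref{prop:lean}.

\medskip
\noindent\emph{Case 1: some bag meets $q$ segments.}
Choose in this bag one vertex from each of $q$ segments. The resulting set $Z$ is well-linked. Let $H$ be the union of $L$ and of a shortest connector for each of the at most $4^q$ pairs of subsets of $Z$ of equal size. Then $Z$ is well-linked in $H$, and $x(H)\le x(L)+q4^q$ by tameness. Lemma~\ref{lem:thick} gives an equivalent linkage of length at most $x(H)-M\le x(L)-1$.

\medskip
\noindent\emph{Case 2: every bag meets fewer than $q$ segments.}
We first extract a chain of separations.

\begin{claim}\label{cl:chain}
There are separations $(A_1,B_1),\dots,(A_r,B_r)$ of the same order $c<q$, with $A_1\subseteq\dots\subseteq A_r$ and $B_1\supseteq\dots\supseteq B_r$, such that $A_1\cap B_1$ and $A_r\cap B_r$ are linked and, for every $i<r$, some segment is disjoint from $A_i\cup B_{i+1}$.
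\end{claim}

\begin{claimproof}
Root $T$, and let the \emph{top} of a segment be the highest node whose bag meets it. The vertices of $2^a$ consecutive segments form a connected set. So one of these segments has a top that is an ancestor of, or equal to, all the other tops. If $a\ge1$, removing this segment leaves $2^{a-1}$ consecutive segments. By induction, some path $R$ starting at the root contains the tops of $d$ segments.

Every node is the top of fewer than $q$ segments. Hence $R$ begins with $(2r)^q+1$ consecutive subpaths, called \emph{blocks}, each containing the tops of at least $q$ and fewer than $2q$ segments. For every block but the last, select an edge of least adhesion among the edges of $R$ whose upper end is in that block.

In any sequence of $(2r)^q$ numbers that takes at most $q$ values, there are $2r$ equal entries with no smaller entry between them. Indeed, if the least value occurs fewer than $2r$ times, then it is absent from some $(2r)^{q-1}$ consecutive entries, and we use induction. Apply this to the adhesions of the selected edges and keep every second one of the $2r$ edges obtained. This gives edges $e_1,\dots,e_r$, from the root downwards, of the same adhesion $c$. No edge between $e_1$ and $e_r$ has smaller adhesion, and a whole block lies between $e_i$ and $e_{i+1}$.

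Let $(A_i,B_i)$ be the separation defined by $e_i$, where $A_i$ is the side of the root. The first and the last separator are linked by Proposition~\ref{prop:lean}. At least $q$ segments have their tops between $e_i$ and $e_{i+1}$. They avoid $A_i$ and meet $A_{i+1}$. One of them avoids $A_{i+1}\cap B_{i+1}$, which is contained in a bag, and hence it avoids $B_{i+1}$.
\end{claimproof}

Let $Q$ be a shortest connector between $A_1\cap B_1$ and $A_r\cap B_r$, with paths $Q_1,\dots,Q_c$. By tameness, $x(Q)\le q$. Each $Q_h$ meets $A_i\cap B_i$ in exactly one vertex $v_{i,h}$. It runs in $A_i\setminus B_i$ before this vertex and in $B_i\setminus A_i$ after it. The \emph{type} of an index $i$ records
\begin{itemize}
\item which terminals of $L$ lie in $A_i$,
\item for each $h$, which path of $L$, if any, contains $v_{i,h}$, and
\item which pairs among the terminals and the vertices $v_{i,1},\dots,v_{i,c}$ lie in a common component of $L[A_i]$, where $v_{i,h}$ is referred to by its index $h$.
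\end{itemize}
By the choice of $r$, two indices $i<j$ have the same type. For each path $P$ of $L$, let $G_P$ be the union of $P[A_i]$, of $P[B_j]$, and of the subpaths of $Q_h$ from $v_{i,h}$ to $v_{j,h}$ for all $h$ with $v_{j,h}\in V(P)$. These subpaths have both ends on $P$ and no inner vertex in $A_i\cup B_j$. Hence the graphs $G_P$ are pairwise disjoint.

We check that $G_P$ connects the ends of $P$. Each end of a component of $P[A_j]$ is a terminal or a vertex $v_{j,h}$. Since the types agree, the corresponding terminals and vertices $v_{i,h}$ lie in one component of $P[A_i]$. So $G_P$ connects the two ends of every component of $P[A_j]$. All other vertices and edges of $P$ belong to $P[B_j]$, and the assertion follows.

Let $S$ be a segment disjoint from $A_i\cup B_{i+1}$, and hence from $A_i\cup B_j$. We have shown that the subgraph induced by $(V(L)\setminus V(S))\cup V(Q)$ contains a linkage equivalent to $L$. Any linkage in this subgraph has length at most $x(L)-M+q\le x(L)-1$.

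\medskip
The algorithm does not need the decomposition. For Case~1 it tries all choices of $Z$. For Case~2 it tries all segments $S$ and a shortest connector $Q$ for every pair of linked sets of size less than $q$, and applies Proposition~\ref{prop:alg}. Shortest connectors are found by minimum-cost flow.
\end{proof}

\section{Cuts from long connectors}\label{sec:moat}

Let $A$ and $B$ be linked sets of size $j$. A \emph{moat} for $(A,B)$ is a sequence of separations $(C_1,D_1),\dots,(C_m,D_m)$, together with partitions $C_i\cap D_i=F_i\cup P_i$ and positive numbers $p_i$, such that:
\begin{enumerate}
\item[(M1)] $A\subseteq C_1\subseteq\dots\subseteq C_m$ and $D_1\supseteq\dots\supseteq D_m\supseteq B$;
\item[(M2)] $|F_i|=j-1$, and for every $v\in P_i$ some $(A,B)$-connector avoids $P_i\setminus\{v\}$;
\item[(M3)] $\sum_ip_i\ge1$, and $\sum_{i:\,v\in P_i}p_i\le x(v)$ for every vertex $v$.
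\end{enumerate}
As $|F_i|<j$, each $P_i$ meets every $(A,B)$-connector, and in particular it is not empty. By (M2) it is a minimal set with this property. This minimality is what will allow us to count the cuts.

\begin{lemma}\label{lem:moat}
For fixed $q$, if $G$ is not $q$-tame, then one can find in polynomial time linked sets $A,B$ of size at most $q$ and a moat for $(A,B)$.
\end{lemma}

\begin{proof}
For lengths $z$, let $\ell_z$ be the least length of an $(A,B)$-connector, where $(A,B)$ is a pair that violates tameness and has the smallest possible size $j$. Dropping one path from a connector leaves a pair of linked sets of size $j-1$. So there is a union $Q$ of $j-1$ disjoint paths from $A$ to $B$ with $x(Q)\le j-1$. Let $x_0$ be $0$ on $Q$ and equal to $x$ elsewhere. Since $\ell_x>j$, we have $\ell_{x_0}>1$.

By the integrality of minimum-cost flows and linear programming duality,
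\[
\ell_z=\max_{y\ge0}\ \big(j\cdot\dist_{z+y}(A,B)-y(G)\big),
\]
where $\dist_{z+y}(A,B)$ is the least $(z+y)$-length of a path from $A$ to $B$. By solving one linear program we can therefore find $z$ that minimizes $z(G)$ subject to $0\le z\le x_0$ and $\ell_z\ge1$, together with $y\ge0$ such that $\delta:=\dist_{z+y}(A,B)$ satisfies $j\delta-y(G)\ge1$.

Let $\pi(v)$ be the least $(z+y)$-length of a path from $A$ to $v$, where $v$ itself is not counted, and let $\pi(v)=\infty$ if there is no such path. Consider the values $\theta\in(0,\delta)$ that differ from all numbers $\pi(v)$, $\pi(v)+z(v)$, and $\pi(v)+z(v)+y(v)$. For these we define
\begin{align*}
C_\theta&=\{v:\pi(v)<\theta\}, & D_\theta&=\{v:\theta<\pi(v)+z(v)+y(v)\},\\
P_\theta&=\{v:\pi(v)<\theta<\pi(v)+z(v)\}, & F_\theta&=(C_\theta\cap D_\theta)\setminus P_\theta .
\end{align*}
For every edge $uv$ we have $\pi(v)\le\pi(u)+z(u)+y(u)$, so $(C_\theta,D_\theta)$ is a separation. Moreover $A\subseteq C_\theta$ and $B\subseteq D_\theta$. As $z$ vanishes on $Q$, the paths of $Q$ avoid $P_\theta$, and hence $|F_\theta|\ge j-1$. Let $\Theta$ be the set of values $\theta$ with $|F_\theta|=j-1$. A vertex $v$ lies in $F_\theta$ for a set of values of measure at most $y(v)$. So the measure of $\Theta$ is at least
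\[
\int_0^\delta(j-|F_\theta|)\,d\theta\ \ge\ j\delta-y(G)\ \ge\ 1 .
\]
The set $\Theta$ is a union of at most $3n+1$ intervals on which the four sets are constant. Number these intervals from left to right, and let $p_i$ be the measure of the $i$-th. Then (M1), (M3), and the first part of (M2) hold, and (M3) holds even with $z$ in place of $x$.

For each $i$, let $P_i'\subseteq P_i$ be a minimal set that meets all $(A,B)$-connectors, and let $z'(v)=\sum_{i:\,v\in P'_i}p_i$. Then $z'\le z$ and $\ell_{z'}\ge\sum_ip_i\ge1$. If $P_i'\ne P_i$ for some $i$, then $z'(G)<z(G)$, which contradicts the choice of $z$. So every $P_i$ is minimal, and this is the second part of (M2).
\end{proof}

\section{Taming a weighted graph}\label{sec:tame}

To prove Theorem~\ref{thm:tame}, we delete one set $P_i$ of a moat for as long as the graph is not tame. The choice of $i$ is guided by the following structure. Splitting a graph along small separations in order to reduce its number of boundary vertices is an idea from recursive understanding~\cite{GKMW}. Here it serves to bound the number of deletions.

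\paragraph{Cell systems.}
A \emph{cell} is a pair $(H,T)$, where $H$ is a subgraph of $G$ and $T\subseteq V(H)$. We call $T$ its \emph{boundary} and $V(H)\setminus T$ its \emph{interior}. A \emph{cell system} of $G$ is a family of edge-disjoint cells whose union is $G$, such that an interior vertex of one cell belongs to no other cell. When vertices are deleted from $G$, they are deleted from all cells.

Let $(C,D)$ be a separation of $G$, let $(H,T)$ be a cell, and let $F=C\cap D\cap V(H)$. To \emph{split} $(H,T)$ along $(C,D)$ means to replace it by the cell induced by $C\cap V(H)$, with boundary $(T\setminus D)\cup F$, and the cell induced by $D\cap V(H)$, with boundary $(T\setminus C)\cup F$. Edges inside $F$ go to the first cell only. The result is again a cell system.

Fix $q$ and let $\gamma=2\cdot16^q+1$. The \emph{rank} of a cell $(H,T)$ is defined as follows. If $|T|>2q$, the cell is \emph{wide} and its rank is $\gamma(|T|-2q)$. Otherwise the cell is \emph{narrow}, and its rank is the number of ordered pairs of non-empty subsets of $T$ that are linked in $H$, which is at most $16^q$. In both cases the rank lies between $\gamma(|T|-2q)$ and $\gamma|T|$. The rank of a system is the sum of the ranks of its cells. Three facts follow directly from the definition:
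\begin{itemize}
\item deleting a vertex does not increase the rank;
\item deleting a boundary vertex decreases it;
\item splitting a cell along a separation of order at most $q$ increases it by at most $4q\gamma$.
\end{itemize}
For the last one, note that the two new boundaries have at most $|T|+2q$ vertices in total.

Given a moat for $(A,B)$, we call a cell \emph{special} if its interior meets $A\cup B$. If $|A|=|B|\le q$, there are at most $2q$ special cells.

\begin{lemma}\label{lem:rank}
Consider a cell system and a moat for a pair $(A,B)$ of size $j\le q$. Suppose that $P_i$ is not contained in the union of the interiors of the special cells. Then we can decrease the rank of the system by deleting $P_i$ and splitting at most one cell.
\end{lemma}

\begin{proof}
We may assume that $P_i$ contains no boundary vertex of any cell. Then some $v\in P_i$ lies in the interior of a cell $(H,T)$ that is not special. Let $c=|F_i\cap V(H)|$, so that $c<q$.

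By (M2), some $(A,B)$-connector avoids $P_i\setminus\{v\}$. Each of its $j$ paths meets $C_i\cap D_i$ in exactly one of the $j$ vertices of $F_i\cup\{v\}$. It runs in $C_i$ up to this vertex and in $D_i$ from there on. For each of the $c+1$ vertices of $F_i\cup\{v\}$ that lie in $H$, take the maximal subpath of the connector that contains this vertex and is a subgraph of $H$. An end of such a subpath lies in $A\cup B$ or is incident with an edge of another cell. In both cases it belongs to $T$. We have thus found sets $A'\subseteq T\cap C_i$ and $B'\subseteq T\cap D_i$ of size $c+1$ that are linked in $H$. They are not linked in $H-P_i$, where $c$ vertices separate them. If the cell is narrow, deleting $P_i$ therefore decreases its rank.

If the cell is wide, we delete $P_i$ and split the cell along $(C_i\setminus P_i,D_i\setminus P_i)$. Because of $A'$ and $B'$, each new boundary has at most $|T|-(c+1)+c=|T|-1$ vertices. Together they have at most $|T|+2c$. The sum of the two new ranks is at most
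\[
\gamma(|T|+2c-4q),\qquad 16^q+\gamma(|T|-1-2q),\qquad\text{or}\qquad 2\cdot16^q,
\]
according to whether two, one, or none of the new cells are wide. Each of these numbers is less than $\gamma(|T|-2q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Write $\vol(U)=\sum_{v\in U}w(v)x(v)$, so that $\nu=\vol(V(G))$. We first delete all vertices of weight at most $\nu/n$, at a cost of at most $\nu$. If nothing remains, we are done. Otherwise let $w_0>\nu/n$ be the least remaining weight. The \emph{scales} are those numbers among $2\nu,\nu,\nu/2,\dots$ that are at least $w_0$. Their number $\rho$ is $\Oh(\log n)$, and for integer weights it is also $\Oh(\log(\nu+2))$. For every scale $\omega$ we keep a separate cell system $\mathcal{S}_\omega$ of the current graph. Initially it consists of one cell with empty boundary. Let $s_\omega=\omega/(16q\rho)$.

While the current graph is not $q$-tame, we compute a moat by Lemma~\ref{lem:moat} and proceed as follows. By (M3), every vertex set $U$ satisfies
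\begin{equation}\label{eq:vol}
\sum_ip_i\,w(P_i\cap U)\le\vol(U).
\end{equation}
In particular $\sum_ip_iw(P_i)\le\nu$, so the numbers $p_i$ with $w(P_i)\le2\nu$ add up to at least $1/2$. As $w(P_i)\ge w_0$ for all $i$, there is a scale $\omega$ such that $I=\{i:\omega/2<w(P_i)\le\omega\}$ satisfies $\sum_{i\in I}p_i\ge1/(2\rho)$. Hence
\begin{equation}\label{eq:class}
\sum_{i\in I}p_i\,w(P_i)\ge\frac{\omega}{4\rho}=4qs_\omega .
\end{equation}
We now perform a \emph{step at scale $\omega$}, which is of one of two kinds.

\smallskip
\noindent\emph{First kind.} If for some $i\in I$ the set $P_i$ is not contained in the union of the interiors of the special cells of $\mathcal{S}_\omega$, we delete $P_i$ and update $\mathcal{S}_\omega$ as in Lemma~\ref{lem:rank}.

\smallskip
\noindent\emph{Second kind.} Otherwise, by~\eqref{eq:class}, the interior $U$ of some special cell satisfies $\sum_{h\in I}p_hw(P_h\cap U)\ge2s_\omega$. Let $i\in I$ be the first index for which the terms with $h\le i$ add up to at least $s_\omega$. Then the terms with $h\ge i$ also add up to at least $s_\omega$. We delete $P_i$ and split this cell along $(C_i\setminus P_i,D_i\setminus P_i)$. By (M1), $P_h\subseteq C_i$ for $h\le i$ and $P_h\subseteq D_i$ for $h\ge i$. So~\eqref{eq:vol} gives
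\begin{equation}\label{eq:halves}
\vol(U)\ge2s_\omega,\qquad \vol(U\cap C_i)\ge s_\omega,\qquad \vol(U\cap D_i)\ge s_\omega .
\end{equation}

In the systems of the other scales we only delete $P_i$. Every step removes a vertex, so the algorithm stops in polynomial time with a $q$-tame graph.

It remains to count the steps at a fixed scale $\omega$. Let $s=s_\omega$, and let $\Psi$ be the sum of $\max\{\vol(U)-s,\,0\}$ over the interiors $U$ of the cells of $\mathcal{S}_\omega$. Initially $\Psi\le\nu$, and neither deleting nor splitting increases $\Psi$. In a step of the second kind, the interior $U$ is replaced by the disjoint sets $U\setminus D_i$ and $U\setminus C_i$. By~\eqref{eq:halves}, each has volume at most $\vol(U)-s$. Whether two, one, or none of them have volume above $s$, they contribute at most $\vol(U)-2s$ to $\Psi$. So $\Psi$ drops by at least $s$, and there are at most $\nu/s$ steps of the second kind.

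The rank of $\mathcal{S}_\omega$ is a non-negative integer and is initially $0$. It increases only in steps of the second kind at scale $\omega$, by at most $4q\gamma$ each time, and it decreases in every step of the first kind at scale $\omega$. So there are at most $4q\gamma\nu/s$ steps of the first kind.

A step at scale $\omega$ costs at most $\omega$. The steps at this scale therefore cost at most $(4q\gamma+1)\,\omega\nu/s=16q(4q\gamma+1)\rho\nu$ in total. Summing over the scales, we get $w(Y)\le\nu+16q(4q\gamma+1)\rho^2\nu$.
\end{proof}

\section{The rounding algorithm}\label{sec:round}

We never solve~\eqref{eq:lp}. Instead we use the standard round-or-cut scheme, in which a failure of the rounding exhibits a violated constraint.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We put the vertices of weight zero into the cover and delete them. We may then assume that some pattern of $\D$ is still realized, so that $\lp$ is at least the least weight $w_{\min}>0$. Let $q$ and $\lambda$ be as in Theorem~\ref{thm:short}.

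Given any $x\in[0,1]^{V(G)}$, apply Theorem~\ref{thm:tame} to the lengths $2\lambda x$, and use Proposition~\ref{prop:alg} to test whether the resulting set $Y$ is a cover. If it is not, we obtain a linkage in $G-Y$ whose pattern is in $\D$. Since $G-Y$ is $q$-tame for the lengths $2\lambda x$, Theorem~\ref{thm:short} turns it into an equivalent linkage $L$ with $x(L)\le1/2$. So in polynomial time we find either a cover or a constraint of~\eqref{eq:lp} that $x$ violates.

For $\tau=w_{\min},2w_{\min},4w_{\min},\dots$ we run the ellipsoid method~\cite{GLS} on the polytope of all $x\in[0,1]^{V(G)}$ that are feasible for~\eqref{eq:lp} and satisfy $\sum_vw(v)x(v)\le\tau$. For a query point we first check the bounds on $x$ and on its cost, and then call the procedure above. We stop as soon as it returns a cover. If this does not happen, every query has been answered by a violated inequality, and after polynomially many queries the method certifies that the polytope is empty, that is, $\lp>\tau$. A cover is therefore found for some $\tau\le2\,\lp$. It comes from an application of Theorem~\ref{thm:tame} with $\nu\le2\lambda\tau\le4\lambda\cdot\lp$, which gives both bounds.
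\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A minor-closed class is defined by finitely many excluded minors~\cite{RS20}, and containing a fixed minor is equivalent to containing one of finitely many topological minors. So in all cases there is a finite set $\mathcal{J}$ of graphs such that $G\in\F$ if and only if $G$ contains no subdivision of a member of $\mathcal{J}$. Let $k$ be the maximum of $|V(J)|+|E(J)|$ over $J\in\mathcal{J}$.

Obtain $G'$ from $G$ by subdividing every edge once, so that $V(G')=V(G)\cup E(G)$. For every $J\in\mathcal{J}$ and every injection $\varphi:V(J)\to V(G)$, we put into $\D$ all patterns formed in the following way. Each vertex $u$ of $J$ contributes the one-vertex path $\varphi(u)$. Each edge $uv$ of $J$ contributes a pair that consists of a neighbor of $\varphi(u)$ and a neighbor of $\varphi(v)$ in $G'$, possibly equal. There are polynomially many such patterns. The vertex sets of the linkages with pattern in $\D$ are exactly the sets $V(H)\cup E(H)$, where $H\subseteq G$ is a subdivision of a member of $\mathcal{J}$. Hence a set $S\subseteq V(G)$, or $S\subseteq E(G)$, is a cover if and only if $G-S\in\F$.

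We may assume that the deletion problem has a solution. The vertices of $G'$ that stand for deletable objects keep their weights. All others get an integer weight larger than the sum of the given weights times the ratio of Theorem~\ref{thm:cover}. Then $\lp\le\opt$, and the cover found by Theorem~\ref{thm:cover} contains only deletable objects and has the required weight.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:cover} allows an arbitrary list of patterns. It therefore also covers rooted and labelled versions of Theorem~\ref{thm:main}, in which only subdivisions with branch vertices in prescribed sets have to be destroyed. By duality, it also gives a packing and covering statement with capacities. For every fixed graph $J$ and integer capacities on the vertices, or on the edges, of a graph, either the models of $J$ can be packed fractionally to a value of $t$, or they can all be met by a set of capacity $\Oh_J(t\log^2(t+2))$.

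The question of Kim, Lee, and Thilikos~\cite{KLT} about a constant ratio for all minor-closed classes is not settled by our result. Appendix~\ref{app} shows two separate reasons why it needs a stronger lower bound than~\eqref{eq:lp}. One is the familiar example of dense graphs of large girth. The other appears already for planarization on graphs of treewidth four, and is caused by cuts that pass through many nested parts with small boundary.

The two logarithms in our bound resemble these two examples. One is lost in~\eqref{eq:class}, where a scale is selected as in region growing, and the other in the sum over the scales. We do not know whether both losses can be forced at the same time. A bound of $\Oh_q(\log n)\cdot\nu$ in Theorem~\ref{thm:tame} would determine the integrality gap up to a constant factor, because the rest of the proof loses only constants. We also do not know whether the degree of the running time can be made independent of $\F$.

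\appendix
\section{Limits of the relaxation}\label{app}

For \WVD, the natural relaxation asks for lengths $x$ under which every subgraph outside $\F$ has length at least $1$. The proof of Theorem~\ref{thm:main} bounds its integrality gap by $\Oh_\F(\log^2n)$, since such an $x$, extended by zeros, is feasible for~\eqref{eq:lp}.

The following lower bound is folklore. Let $\F$ be a proper minor-closed class that contains all forests. There is an integer $c$ such that every graph of $\F$ on $n$ vertices has at most $cn$ edges. Take a $4c$-regular graph with unit weights and girth $g=\Omega(\log n)$. The constant length $1/g$ is feasible, while every solution has at least $n/4$ vertices. So the gap is $\Omega(\log n)$.

The gap remains unbounded on very sparse inputs.

\begin{lemma}
If $\F$ is the class of planar graphs, the integrality gap is $\Omega(\log n/\log\log n)$ already on weighted graphs of treewidth at most four.
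\end{lemma}

\begin{proof}
Let $m\ge4$ be even. We define graphs $H_0,\dots,H_m$, each with two \emph{poles} $b$ and $c$. The graph $H_0$ is a path $bvc$, and we call $v$ \emph{light}. The graph $H_{i+1}$ has poles $b,c$ and vertices $u_1,\dots,u_m$. The pole $b$ is adjacent to the $u_j$ with $j$ odd, and $c$ to those with $j$ even. In addition, for each $j$ modulo $m$, there is a copy of $H_i$ with poles $u_j$ and $u_{j+1}$, called a \emph{child}. Let $G=H_m+bc$. It has $m^m$ light vertices and $\Oh(m^m)$ vertices in all. Light vertices get weight $1$, and the others get weight $m^m$. The graph $G$ is built by $2$-sums from triangles and from graphs that are a cycle plus two vertices, so $\tw(G)\le4$.

Let $x$ be $1/m$ on light vertices and $0$ elsewhere. Its cost is $m^{m-1}$. To see that it is feasible, delete all but at most $m-1$ light vertices. We show by induction on $i$ that what remains of a copy of $H_i$ is planar, even with an edge added between its poles. This is clear for $i=0$. For $i\ge1$, some child has no light vertex left. Its poles then lie in different components of it, so it contributes only planar parts attached at single vertices. The rest arises from a path on $u_1,\dots,u_m$ together with $b$ and $c$, which is a planar graph, by $2$-sums with planar graphs. Hence every non-planar subgraph of $G$ has at least $m$ light vertices.

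Now let $S$ be a set of light vertices such that $G-S$ is planar. Call a copy of $H_i$ \emph{broken} if $S$ separates its poles within that copy. All children of a broken copy are broken, so $S$ contains all its light vertices. By induction from the top, the poles of every copy are joined by a path that has no light vertex and no inner vertex in the copy. So if a copy with $i\ge1$ had no broken child, $G-S$ would contain a subdivision of $K_{3,3}$ with sides $\{b,u_2,u_4\}$ and $\{c,u_1,u_3\}$. Thus every such copy has a broken child, and at most $(m-1)^m$ light vertices lie outside $S$.

Every solution therefore has weight at least $m^m-(m-1)^m\ge m^m/2$, and the gap is at least $m/2=\Omega(\log n/\log\log n)$.
\end{proof}

\end{document}
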